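\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\LP}{\mathrm{LP}}

\begin{document}
\title{Grids Are the Only Obstruction to Routing:\\ Disjoint Paths in Grid-Minor-Free and in $4$-Edge-Connected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the connection between grid minors and routing on disjoint paths. In the $(g\times g)$-grid, a multicommodity flow can have value $\Omega(g)$ while only one demand pair can be routed on disjoint paths. We show that, up to polylogarithmic factors, grids account for the whole gap. In an $n$-vertex graph with no $(g\times g)$-grid minor, the flow relaxation of Node-Disjoint Paths can be efficiently rounded with a loss of $g\cdot\poly\log n$. For graphs of bounded degree, it is enough to exclude flat grid-like regions.

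As a consequence, we obtain a polylogarithmic approximation algorithm for Edge-Disjoint Paths, with no congestion, in all $4$-edge-connected graphs and in all Eulerian graphs. Such a guarantee was previously known for graphs of edge-connectivity $\Omega(\log^5 n)$, for planar graphs that are Eulerian or $4$-edge-connected, and for routing with congestion $2$. Our result contains all of these, apart from the exact polylogarithmic factors. The constant $4$ is best possible.
\end{abstract}

\section{Introduction}

The Excluded Grid Theorem of Robertson and Seymour~\cite{RS5} says that there is a function $f$ such that treewidth $f(g)$ forces the $(g\times g)$-grid as a minor. Among its main applications is their algorithm for routing a fixed number of demand pairs on disjoint paths~\cite{RS13}. That algorithm rests on a dichotomy: a highly connected part of a graph either contains a large clique minor, where paths can be permuted at will, or a large flat wall, where they cannot cross. In this paper we ask for the quantitative form of this dichotomy when the number of paths is large. How much routing capacity can a graph lose because of its grids?

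In the Node-Disjoint Paths problem (NDP), we are given an $n$-vertex graph and a collection of pairs of its vertices, called demand pairs. The goal is to connect as many pairs as possible by node-disjoint paths. In the Edge-Disjoint Paths problem (EDP), the paths only need to be edge-disjoint. The standard relaxation maximizes the total flow between the pairs, with at most one unit per pair and at most one unit through each vertex, or each edge, respectively. We denote its value by $\LP$.

On the negative side, the integrality gap of the relaxation is $\Omega(g)$ for NDP in the $(g\times g)$-grid. It is $\Omega(\sqrt n)$ for EDP in walls~\cite{GVY}, and hence in $3$-edge-connected cubic planar graphs. In grids and walls the two problems are hard to approximate within a factor $2^{\log^{1-\epsilon}n}$, under a standard complexity assumption~\cite{CKN}.

On the positive side, polylogarithmic approximations for EDP are known under several assumptions, each of which rules out walls in its own way. Kleinberg~\cite{Kle} obtained one for Eulerian planar graphs, and Kawarabayashi and Kobayashi~\cite{KK} for $4$-edge-connected planar graphs. Without planarity, Rao and Zhou~\cite{RZ} required edge-connectivity $\Omega(\log^5 n)$. A line of work that grew out of their result~\cite{And,Chu} led to the algorithm of Chuzhoy and Li~\cite{CL}, which works in every graph but may use each edge twice. The same methods gave the first polynomial bound on $f(g)$, due to Chekuri and Chuzhoy~\cite{CC}. Chuzhoy and Tan~\cite{CT} reduced the bound to $O(g^9\poly\log g)$, and the exponents $8$ and $6$ were announced recently~\cite{Bon,Haj}.

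Our main results are the following two theorems. An algorithm is called \emph{efficient} if it is randomized, runs in polynomial time, and succeeds with high probability.

\begin{theorem}\label{thm:edp}
There is an efficient algorithm that, given an instance of EDP in an $m$-edge multigraph with no edge cut of size $1$ or $3$, routes $\LP/\poly\log m$ demand pairs on edge-disjoint paths. In particular, this holds for all $4$-edge-connected graphs and all Eulerian graphs.
\end{theorem}

Doubling the edges of any graph makes it Eulerian, so Theorem~\ref{thm:edp} includes routing with congestion~$2$. (The loss in~\cite{CL} is polylogarithmic in the number of pairs, while ours is polylogarithmic in the size of the graph.) The theorem fails for $3$-edge-connected graphs. By the hardness of routing with constant congestion~\cite{ACG}, a loss of $\log^{\Omega(1)}n$ cannot be avoided under a standard complexity assumption.

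\begin{theorem}\label{thm:grid}
There is an efficient algorithm that, given an instance of NDP in an $n$-vertex graph with no $(g\times g)$-grid minor, routes $\LP/(g\cdot\poly\log n)$ demand pairs on node-disjoint paths.
\end{theorem}

The linear dependence on $g$ is optimal. Theorem~\ref{thm:grid} does not imply Theorem~\ref{thm:edp}, since $4$-edge-connected graphs may have large grid minors. For that we need a version that excludes only flat grids. In Section~\ref{sec:prelim} we define a \emph{junction of order $w$}: a region that is traversed by $w$ disjoint vertical paths and by $w$ disjoint horizontal paths, in which no vertical path can avoid a horizontal one.

\begin{theorem}\label{thm:junction}
There is an efficient algorithm that, given an instance of NDP in an $n$-vertex graph with maximum degree $\Delta$ and no junction of order $w$, routes $\LP/(w^2\poly(\Delta\log n))$ demand pairs on node-disjoint paths.
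\end{theorem}

\begin{corollary}\label{cor:seven}
NDP has an efficient $\poly(\Delta\log n)$-approximation algorithm in $4$-connected graphs with minimum degree at least $7$ and maximum degree $\Delta$.
\end{corollary}

The proof also gives the following statement about minors.

\begin{theorem}\label{thm:minor}
There is a constant $c$ such that, for all $g,h\ge 2$, every graph of treewidth at least $c\,gh\log^c(gh)$ contains either the $(g\times g)$-grid as a minor, or every graph with at most $h$ vertices and edges as a minor.
\end{theorem}

Thus graphs that exclude both $K_t$ and the $(g\times g)$-grid have treewidth $t^2g\cdot\poly\log(tg)$. This should be compared with the bound $O(t^2g+t^{2304})$ of Gorsky, Stamoulis, Thilikos and Wiederrecht~\cite{GSTW}, which we use with polylogarithmic $t$. We do not determine $f(g)$ here, and the conjecture $f(g)=\Theta(g^2\log g)$ of~\cite{RST} is not addressed. The exponents of the logarithms in our bounds are large, and we have not tried to optimize them.

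\medskip\noindent{\bf Our Techniques.}
As in~\cite{RZ,Chu,CL,CT}, the aim is to embed a large expander into the graph, using the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV}. The difficulty is to keep the paths of different rounds of the game disjoint. Chuzhoy and Tan do so with a crossbar, which they find unless the graph has a large grid minor, at a polynomial loss in width. Rao and Zhou instead give each round a random subset of the edges. This loses only polylogarithmic factors, but it needs a large minimum cut, and vertices at which paths may cross.

We show that a graph without large grids can simulate a graph of the kind that Rao and Zhou need. Its vertices will be disjoint clique minors of polylogarithmic order, that we call \emph{routers}.

We first partition the graph into well-linked \emph{cells} with small boundary, following the clustering method of~\cite{Rac,And,Chu,CC}. The boundary of a cell is not much larger than the excluded grid, so we can afford to apply the polynomial graph minor theorems of~\cite{KTW,GSW,GSTW} inside it. They give a clique minor attached to the boundary. We then show that the whole cell can be cut into pairwise adjacent connected \emph{bags} that share its boundary almost evenly. This step uses confluent flows~\cite{Che}.

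The point of the bags is that they are much lighter than the cells. An expanding set of bags whose volume exceeds the maximum size of a cell is then large enough to contain a router. An expanding set of smaller volume, with few edges leaving it, can be merged to improve the partition into cells. No case lies in between, so we can keep adding routers until they can absorb a flow from the whole graph. A second confluent flow extends the routers to a partition, and a random matching between their branch sets supplies the edges of the simulated graph.

\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:main} we state the structural theorem and derive Theorems~\ref{thm:grid}, \ref{thm:junction} and~\ref{thm:minor} from it. We prove the structural theorem in Section~\ref{sec:build}, and Theorem~\ref{thm:edp} and Corollary~\ref{cor:seven} in Section~\ref{sec:nojunction}.

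\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $n$ is assumed to be sufficiently large. A vertex set is \emph{connected} if it induces a connected subgraph. Two disjoint sets are \emph{adjacent} if an edge joins them, and $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$. A \emph{model} of a graph $F$ assigns disjoint connected \emph{branch sets} to the vertices of $F$, so that adjacent vertices get adjacent sets. An \emph{expander} is a multigraph in which at least $|X|/2$ edges leave every set $X$ of at most half of the vertices.

\medskip\noindent{\bf Well-linkedness.}
Our graphs may have edge weights, and they may have \emph{stubs}, which are edges with only one end. Weights are $1$ by default. We write $e(X,Y)$ for the total weight of the edges between $X$ and $Y$. The \emph{boundary edges} of $X$ are the edges leaving $X$ together with the stubs at $X$. Their total weight is $\out(X)$, and their ends in $X$ are the \emph{boundary vertices} of $X$. For $Y\subseteq X$, let $b_X(Y)$ be the weight of the boundary edges of $X$ that have an end in $Y$.

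\begin{definition}
A set $X$ is $\alpha$-well-linked if it is connected and $e(Y,Y')\ge\alpha\min\{b_X(Y),b_X(Y')\}$ for every partition $(Y,Y')$ of $X$.
\end{definition}

The next lemma is the standard well-linked decomposition (see e.g.~\cite{Rac,Chu}). We recall its proof in the Appendix.

\begin{lemma}\label{lem:decomp}
Let $X$ be a vertex set in a graph with at most $n$ vertices and weights between $1/\poly(n)$ and $\poly(n)$, and let $0<\epsilon\le1$. We can efficiently partition $X$ into $\Omega(\epsilon/\log^2n)$-well-linked sets $Y$ with $\out(Y)\le\out(X)$, so that the edges between different sets have total weight at most $\epsilon\cdot\out(X)$.
\end{lemma}

\noindent{\bf Flows and Cuts.}
The first result below is the confluent flow theorem of Chen et al.~\cite{Che}. The sets in it are the trees of the confluent flow, with the unused vertices attached arbitrarily.

\begin{theorem}[\cite{Che}]\label{thm:confluent}
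Consider a connected graph with at most $n$ vertices, non-negative supplies at the vertices, and a set of sinks. Suppose the supplies can be sent to the sinks so that at most $\theta$ units start at or enter any vertex. Then we can efficiently partition the vertices into connected sets, each containing exactly one sink and having total supply $O(\theta\log n)$.
\end{theorem}

In each round of the \emph{cut-matching game} on a set of even cardinality, the cut player splits the set into two equal halves, and the opponent returns a perfect matching between them.

\begin{theorem}[\cite{KRV}]\label{thm:krv}
On a set of at most $n$ elements, the cut player has an efficient strategy under which the union of the matchings is an expander after $O(\log^2n)$ rounds.
\end{theorem}

We also use the fact that a weighted graph with at most $n$ vertices and minimum cut at least $\lambda$ has at most $n^{O(j)}$ cuts of weight at most $j\lambda$, for every integer $j\ge1$~\cite{KS}.

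\medskip\noindent{\bf Minors and Walls.}
Let $\mathcal W$ be a wall in a graph $J$, with outer cycle $O$, and let $U$ be the component of $J-V(O)$ that contains the center of $\mathcal W$. The only consequence of $\mathcal W$ being \emph{flat} in $J$ that we use is this: the graph formed by $O$, $J[U]$ and the edges between them has no two disjoint paths that join the two pairs of opposite corners of $\mathcal W$.

\begin{theorem}\label{thm:gm}
There is a constant $c$ such that the following hold for all integers $t,g\ge2$ and all graphs $J$.
\begin{enumerate}
\item[(a)] \cite{GSW,JW} An efficient algorithm, given $J$ and $t$, finds a model of $K_t$ in $J$ or certifies that $J$ has no $K_{t^c}$ minor.
\item[(b)] \cite{GSTW} If $J$ has no $K_t$ minor and has treewidth at least $t^cg$, then it has a $(g\times g)$-grid minor.
\item[(c)] \cite{KTW} If $J$ has no $K_t$ minor and has a $(t^cg\times t^cg)$-grid minor, then there is a set $A$ of at most $t^c$ vertices such that $J-A$ contains a flat $g$-wall.
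\end{enumerate}
\end{theorem}

For (a), the randomized algorithm of~\cite{GSW} runs in time polynomial in both $t$ and $|V(J)|$. It finds either the model or a structural decomposition with parameters $\poly(t)$, and by~\cite{JW} such a decomposition excludes a clique minor of order $\poly(t)$.

We also need the following form of a lemma of Robertson and Seymour~\cite[(5.3)]{RS13}. Their proof, adapted to this form, is in the Appendix.

\begin{lemma}\label{lem:rooted}
Let $T$ be a set of $x$ vertices of a graph $J$. Suppose we are given a model of a clique in $J-T$, with branch sets $B_1,\dots,B_p$, where $p\ge2x$, and no $B_i$ can be separated from $T$ by deleting fewer than $x$ vertices outside $B_i$. Then we can efficiently find a model of $K_x$ in $J$ with one vertex of $T$ in each branch set.
\end{lemma}

\noindent{\bf Junctions.}

\begin{definition}
A junction of order $(a,b)$ in a graph $G$ is a vertex set $U$ with four subsets $U_N,U_E,U_S,U_W$, called its sides, that has the properties below. A path of $G[U]$ is vertical if it joins $U_N$ to $U_S$, and horizontal if it joins $U_W$ to $U_E$.
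\begin{enumerate}
\item[(J1)] Every vertex of $U$ with a neighbor outside $U$ lies in a side.
\item[(J2)] There are $a$ disjoint vertical paths, and there are $b$ disjoint horizontal paths.
\item[(J3)] Every vertical path meets every horizontal path.
\end{enumerate}
A junction of order $(w,w)$ is said to have order $w$.
\end{definition}

\begin{observation}\label{obs:wall}
A graph with a flat $g$-wall, for large enough $g$, has a junction of order $\lfloor g/2\rfloor$.
\end{observation}
\begin{proof}
Let $O$ and $U$ be as above. Split $O$ into four disjoint paths, each starting at a corner and ending just before the next corner in clockwise order. The sides are the sets of neighbors of these paths in $U$. The middle rows and columns of the wall give (J2). A vertical and a horizontal path that are disjoint would extend along the four paths to disjoint paths between opposite corners.
\end{proof}

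Let $P_1,\dots,P_a$ be disjoint vertical paths of a junction, numbered in the order in which some horizontal path $Q$, directed from $U_W$ to $U_E$, first meets them. For all $i<j$:
\begin{equation}\label{eq:order}
\begin{array}{l}
\text{in $G[U]-P_j$, the path $P_i$ is connected to $U_W$ and not to $U_E$;}\\
\text{in $G[U]-P_i$, the path $P_j$ is connected to $U_E$ and not to $U_W$.}
\end{array}
\end{equation}
Indeed, the first line follows from the initial segment of $Q$ and (J3). Hence the last vertex of $Q$ in $P_i\cup P_j$ lies on $P_j$, which gives the second line.

\begin{lemma}\label{lem:split}
A junction of order $R$ contains $\lfloor R/(w+2)\rfloor^2$ disjoint junctions of order $w$.
\end{lemma}
\begin{proof}
It is enough to find $\lfloor a/(w+2)\rfloor$ disjoint junctions of order $(w,b)$ in a junction of order $(a,b)$, as we can then repeat the argument in the other direction. Divide $P_1,\dots,P_a$ into groups of $w+2$ consecutive paths. For a group $P_i,\dots,P_l$, let $U'$ be the union of the components of $G[U]-P_i-P_l$ that contain one of $P_{i+1},\dots,P_{l-1}$. By~\eqref{eq:order}, $U'$ avoids $U_W\cup U_E$. Let its sides be
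\[U'\cap U_N,\qquad U'\cap N(P_l),\qquad U'\cap U_S,\qquad U'\cap N(P_i).\]
Then (J1) holds. Every horizontal path of $U$ has a subpath between $P_i$ and $P_l$ whose interior avoids both. This subpath meets $P_{i+1}$ by~\eqref{eq:order}, so its interior lies in $U'$. This gives (J2). The segment of $Q$ up to its first vertex on $P_i$ avoids $U'$, and so does the segment from its last vertex on $P_l$. Hence a horizontal path of $U'$ extends to a horizontal path of $U$ without using more vertices of $U'$, which gives (J3).

Finally, in $G[U]-P_l$ all vertices of $U'$ are connected to $U_W$. By~\eqref{eq:order}, all vertices of the sets defined by later groups are connected to $U_E$ in the same graph. So these sets are disjoint from $U'$.
\end{proof}

\section{Proof of the Routing Theorems}\label{sec:main}

We call a graph \emph{$\sigma$-tame} if it has no $(\sigma\times\sigma)$-grid minor, or if it has no junction of order $w$ for some $w\le\sqrt\sigma$. Throughout, $\alpha=1/\log^4n$ and $\gamma=\lfloor\log^3n\rfloor$. The following is our main technical result.

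\begin{theorem}\label{thm:structural}
There is a constant $c_0$ such that the following holds. Let $G$ be a $\sigma$-tame $n$-vertex graph with maximum degree at most $\Delta$, in which some vertices, called terminals, carry one stub each. Let $L=\sigma(\Delta\log n)^{c_0}$, and let $C$ be an $\alpha$-well-linked set containing at least $L$ terminals. Then we can efficiently partition $C$ into connected sets, called blocks, each containing at most $L$ terminals, with the following property.

Suppose we are given $k\ge L$ disjoint pairs of terminals of $C$, each having its members in different blocks. Then we can efficiently select at least $k/L$ of the pairs, and find a model in $G[C]$ of an expander with maximum degree at most $\gamma$, whose vertices are the terminals of the selected pairs, with each terminal lying in its own branch set.
\end{theorem}

We prove this theorem in Section~\ref{sec:build}, and first derive its consequences. The algorithms need not know $\sigma$, since they can try all values.

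\begin{proof}[Proof of Theorems~\ref{thm:grid} and~\ref{thm:junction}]
We may assume that $\LP\ge\log^2n$, since otherwise routing one pair is enough. By randomized rounding~\cite{RT}, we obtain paths for $\LP/2$ of the pairs, such that each vertex lies on at most $\kappa=O(\log n)$ paths. Among them we choose $k\ge\LP/(4\kappa)$ pairwise disjoint pairs, and put a stub on each of their vertices.

For Theorem~\ref{thm:junction}, let $\sigma=w^2$. For Theorem~\ref{thm:grid}, let $\sigma=g$, and delete all edges that lie on none of the paths. The remaining graph still has no $(g\times g)$-grid minor, and its maximum degree is at most $2\kappa$. In both cases it is enough to route $k/(L\poly\log n)$ pairs.

Apply Lemma~\ref{lem:decomp} to $V(G)$ with $\epsilon=1/(4\kappa)$. The resulting sets are $\alpha$-well-linked. At most $k/(2\kappa)$ edges join different sets, so at least $k/2$ of the paths stay inside one set. Consider a set $C$ that contains $k_C\ge1$ pairs. We route $k_C/(L\poly\log n)$ of them in $G[C]$.

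If $k_C<2L$, we route any one pair. Otherwise we apply Theorem~\ref{thm:structural}. If half of the pairs have both members in the same block, we route one pair inside each of at least $k_C/(2L)$ blocks. If not, we obtain a model of an expander on the terminals of $k'\ge k_C/(2L)$ pairs.

In the expander, all these pairs can simultaneously send $\Omega(1/\log n)$ flow with edge congestion $1$~\cite{LLR}. There are at most $\gamma k'$ edges, so half of this flow uses paths with $O(\gamma\log n)$ vertices. One such path meets paths carrying $O(\gamma^2\log n)$ flow in total. A greedy choice therefore gives $\Omega(k'/(\gamma\log n)^2)$ node-disjoint paths. The model turns them into node-disjoint paths of $G[C]$ between the same terminals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Let $k=\lceil c\,gh\log^c(gh)\rceil$, and suppose there is no $(g\times g)$-grid minor. By~\cite{CCsp}, the graph has a minor $G$ with maximum degree $3$, with $n\le\poly(k)$ vertices, and with treewidth $k/\poly\log k$. Then $G$ has a set of $k'\ge k/\poly\log k$ terminals, any two disjoint equal-sized subsets of which are joined by a full set of node-disjoint paths (see e.g.~\cite{Reed}). The component $C$ containing them is $1$-well-linked.

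Apply Theorem~\ref{thm:structural} with $\sigma=g$; if $c$ is large, then $k'\ge4L$. List the terminals block by block, and pair the $i$th with the $(i+\lfloor k'/2\rfloor)$th. No pair lies inside a block, so $G$ has an expander minor with $p\ge k/(g\poly\log k)$ vertices and maximum degree at most $\gamma$. Its balanced separators have $\Omega(p/\gamma)$ vertices. By a theorem of Krivelevich and Nenadov (\cite[Theorem 8.1]{Kri}, in the form used in~\cite{CT}), it contains as a minor every graph with at most $c'p/(\gamma^2\log p)$ vertices and edges, for a constant $c'>0$. This is at least $h$ if $c$ is large.
\end{proof}

\section{Building the Expander}\label{sec:build}

In this section we prove Theorem~\ref{thm:structural}. We work in $G[C]$, and treat every edge leaving $C$ as an additional stub. This does not change the boundary of any subset of $C$. The main parameters are
\[
q=\Delta\lceil\log n\rceil^{22},\qquad z=\sigma q^{3c_1},\qquad \mu=q^4z,\qquad Z=q^9z,\qquad r=q^{10},
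\]
where $c_1\ge4$ is an integer constant that is fixed in Step~1. A cell will have at most $Z$ boundary edges and a bag at most $z$ of them. A router will have $q$ branch sets of volume about $\mu$. We choose $c_0$ last. In particular $L\ge2Z$, so $C$ has at least $2Z$ stubs, and all parameters are at most $n$.

\begin{definition}
A cell is an $\alpha$-well-linked set $S\subseteq C$ with $\out(S)\le Z$.
\end{definition}

The proof has five steps. The first two cut a single cell into bags. The third finds one router, the fourth spreads routers over all of $C$, and the fifth plays the cut-matching game.

\subsection{Step 1: A Clique Attached to the Boundary of a Cell}

This is the only step that uses tameness.

\begin{lemma}\label{lem:clique}
Let $S$ be a cell with $\out(S)>z$. We can efficiently find a model of a clique in $G[S]$, and $r$ disjoint paths in $G[S]$ that start at boundary vertices of $S$ and end in distinct branch sets. The paths may pass through other branch sets.
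\end{lemma}
\begin{proof}
Let $d=\out(S)$, and let $T$ be the set of boundary vertices of $S$. We maintain a graph $J$ with $T\subseteq V(J)\subseteq S$, initially $G[S]$, with two invariants.
\begin{enumerate}
\item[(I1)] We have a model of $J$ in $G[S]$, in which the branch set of each vertex contains that vertex.
\item[(I2)] If two vertices of $J$ are joined by a path of $G[S]$ with no inner vertex in $V(J)$, then they are adjacent in $J$.
\end{enumerate}

Run the algorithm of Theorem~\ref{thm:gm}(a) to look for a model of $K_{3r}$ in $J$. Suppose it finds one. Choose a vertex in each branch set. If $J$ has $r$ disjoint paths from $T$ to the chosen vertices, then we are done by (I1).

Otherwise, by Menger's theorem, some branch set is separated from $T$ by fewer than $r$ vertices outside it. Let $X$ be a smallest such separator over all branch sets, and let $Y$ be the component of $J-X$ containing the separated branch set. At least $2r$ branch sets avoid $X$. They all lie in $Y$, since they are pairwise adjacent. By the minimality of $X$, Lemma~\ref{lem:rooted} applies to them in $J[X\cup Y]$, and gives a clique model with one vertex of $X$ in each branch set. We delete $Y$ from $J$, turn $X$ into a clique, and repeat. Both invariants are preserved, and $J$ gets smaller.

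It remains to rule out the case where $J$ is certified to have no $K_t$ minor, for $t=(3r)^c$. We first show that $J$ has large treewidth. Give each vertex $v$ the weight $b_S(v)\le2\Delta$; the total is $d$. If $J$ has treewidth $\tau-1$, then there is a set $X$ of at most $\tau$ vertices such that every component of $J-X$ has weight at most $d/2$. By (I2), the same holds for $G[S]-X$. Suppose $\tau<\alpha d/(4\Delta)$. Then $X$ has weight at most $d/4$, so some union of components of $G[S]-X$ has weight between $d/4$ and $3d/4$. It is joined to the rest of $S$ by at most $\Delta\tau<\alpha d/4$ edges, contradicting well-linkedness. Hence $\tau\ge\alpha d/(4\Delta)$.

By Theorem~\ref{thm:gm}(b),(c) and Observation~\ref{obs:wall}, the following hold for a large enough absolute constant $c_1$. The graph $J$ has a grid minor of side at least $d/q^{c_1}$. Also, for some set $A$ of at most $q^{c_1}$ vertices, $J-A$ has a junction $U$ of order $R\ge d/q^{c_1}$. Since $d/q^{c_1}>\sigma$, the graph $G$ has a $(\sigma\times\sigma)$-grid minor. So, being $\sigma$-tame, it has no junction of order $w$ for some $w\le\sqrt\sigma$. We now construct one.

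For a component $D$ of $G[S]-V(J)$, its set $N(D)$ of neighbors in $S$ is a clique of $J$, by (I2). Obtain $U^+$ from $U$ by adding every such $D$ for which $N(D)\setminus A$ is a non-empty subset of $U$. We claim that $U^+$, with the sides of $U$, is a junction of order $R-2$ in $G[S]-A$.

For (J1), vertices of $U^+\setminus U$ have no neighbors outside $U^+$ in this graph. If $v\in U$ has such a neighbor, then by (I2) it has a neighbor outside $U$ in $J-A$, so it lies in a side. Property (J3) holds because, by (I2), the vertices of $U$ on a path of $G[U^+]$ form a path of $J[U]$. For (J2), take $R$ disjoint minimal vertical paths of $U$, and drop the first and the last. By~\eqref{eq:order}, the others meet the sides only in their two ends, and they have at least $R\ge3$ vertices. So each of their edges $uv$ has an end, say $v$, that lies in no side. By (I1), $u$ and $v$ are joined by a path inside their two branch sets. Its interior, if non-empty, lies in a component $D$ adjacent to $v$. Then $N(D)\setminus A\subseteq U$ by (J1) for $U$, so $D\subseteq U^+$. Thus the $R-2$ paths lift to disjoint vertical paths of $U^+$. The same holds for horizontal paths, and the claim follows.

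By Lemma~\ref{lem:split}, the number of disjoint junctions of order $w$ in $G[S]-A$ is at least
\[
\left(\frac{R}{6w}\right)^2\ge\frac{d^2}{36\sigma q^{2c_1}}>2d\ge d+\Delta|A|.
\]
So one of them contains no vertex of $T$ and no neighbor of $A$. It is then a junction of $G$, a contradiction.
\end{proof}

\subsection{Step 2: Cutting a Cell into Bags}

\begin{lemma}\label{lem:bags}
Every cell $S$ can be efficiently partitioned into connected, pairwise adjacent sets $a$, called bags, with $1\le b_S(a)\le z$.
\end{lemma}
\begin{proof}
Let $d=\out(S)$. Then $d\ge1$, since $C$ is connected and has stubs. If $d\le z$, one bag is enough. Otherwise apply Lemma~\ref{lem:clique}. Let $v_1,\dots,v_r$ be the first vertices of the paths, and keep only the $r$ branch sets where the paths end.

Let each boundary edge of $S$ supply one unit of flow at its end in $S$, and let each $v_i$ demand $d/r$ units. A set $Y\subseteq S$ contains at most $b_S(Y)$ of the vertices $v_i$, so the absolute value of its net supply is at most $b_S(Y)\,d/r$. The same bound holds for $S\setminus Y$. By well-linkedness, the flow can be routed in $G[S]$ with edge congestion $d/(\alpha r)$. Round it to an integral flow and continue it along the $r$ paths. We get one walk from each boundary edge to a branch set. At most $\lceil d/r\rceil$ walks end in each branch set, and $O(\Delta d/(\alpha r))$ walks visit each vertex.

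We would like to stop each walk at the first branch set it meets, but a few branch sets may be met first by most walks. We give those up. Let $\tau=\lceil2d/r\rceil$. Initially all branch sets are \emph{live} and all walks are \emph{unassigned}. While some live set is the first live set on at least $\tau$ unassigned walks, declare it \emph{dead}, assign $\tau$ of these walks to it, and truncate them where they enter it. At most $d/\tau\le r/2$ sets die.

When the process stops, truncate each unassigned walk at its first live set, if it has one. Fewer than $\tau$ walks now end in each live set. At most $2\tau$ end in each dead set, and these walks avoid all live sets. Match the dead sets to distinct live sets. Since branch sets are pairwise adjacent, the walks ending in a dead set can be continued through it to its partner.

Contract each live set into a sink. The walks form a flow to the sinks in which $O(\Delta d/(\alpha r))$ units visit each vertex. Theorem~\ref{thm:confluent} partitions $S$ into connected sets $a$, each containing one live set, with
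\[
b_S(a)=O\left(\frac{\Delta Z\log n}{\alpha r}\right)=O\left(\frac{\Delta\log^5n}{q}\right)\cdot z\le z.
\]
These sets are pairwise adjacent. Finally, we merge each set with $b_S(a)=0$ into another set.
\end{proof}

\noindent{\bf The Graph of Bags.}
A \emph{clustering} is a partition of $C$ into cells. Its \emph{cost} is $\sum_S\out(S)$. We start with the partition into single vertices. Given a clustering, we cut all cells into bags. The \emph{volume} of a bag $a$ of a cell $S$ is $\vol(a)=b_S(a)$, and the volume of a set of bags is the sum of their volumes.

We define a weighted graph $H$ whose vertices are the bags. Every edge of $G[C]$ between different cells, and every stub, is kept with weight $1$. Any two bags $a,a'$ of the same cell $S$ are joined by an edge of weight $\vol(a)\vol(a')/\out(S)$. The total weight at a bag $a$ is then at most $2\vol(a)\le2z$. The graph $H$ is connected, and bags that are adjacent in $H$ are adjacent in $G$. For a set $X$ of bags, $\st(X)$ denotes the number of its stubs, and $\overline X$ the set of all other bags.

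\begin{definition}
A non-empty set $X$ of bags is loose if $\out_H(X)\le\min\{\vol(X),Z\}/20$.
\end{definition}

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[(a)] If $\st(X)\le\st(\overline X)$, then $\st(X)\le4e_H(X,\overline X)/\alpha$, and so $\out_H(X)\le5e_H(X,\overline X)/\alpha$.
\item[(b)] Given a loose set, we can efficiently find a clustering of smaller cost.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat X$ be the union of the cells that have more than half of their volume in $X$. If a cell has volume $x$ in $X$ and $y$ outside it, then its inner edges contribute $xy/(x+y)\ge\min\{x,y\}/2$ to $e_H(X,\overline X)$. So the bags on which $X$ and $\hat X$ differ have volume at most $2e_H(X,\overline X)$. It follows that
\[e_G(\hat X,C\setminus\hat X)\le3e_H(X,\overline X)\qquad\text{and}\qquad\out_G(\hat X)\le3\out_H(X).\]
Since $C$ is $\alpha$-well-linked, $\min\{\st(X),\st(\overline X)\}\le(3/\alpha+2)\,e_H(X,\overline X)$. This proves (a).

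If $X$ is loose, then the cells in $\hat X$ have total cost at least $0.9\vol(X)$. Replace them with the sets obtained by applying Lemma~\ref{lem:decomp} to $\hat X$ with $\epsilon=1$. These are cells, since $\out_G(\hat X)\le Z$. Their total cost is at most $3\out_G(\hat X)\le0.45\vol(X)$.
\end{proof}

Whenever the algorithm finds a loose set, it improves the clustering and starts over. The cost is a positive integer that is initially at most $(\Delta+1)n$, so this happens polynomially many times. From now on we describe the last run, in which no loose set is found.

\subsection{Step 3: One Router}

\begin{definition}
A router is a model of $K_q$ in $H$, each of whose branch sets has volume between $\mu$ and $2\mu$.
\end{definition}

Let $\varphi=1/\log^7n$. A set $Y$ of bags is \emph{expanding} if $e_H(Y_1,Y_2)\ge\varphi\min\{\vol(Y_1),\vol(Y_2)\}$ for each of its partitions $(Y_1,Y_2)$. The proof of the next lemma uses ball growing, as is usual for minors in expanders (see~\cite{Kri}).

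\begin{lemma}\label{lem:router}
Given an expanding set $Y$ with $\vol(Y)\ge Z$, we can efficiently find a router in $H[Y]$.
\end{lemma}
\begin{proof}
We first choose $q^4$ disjoint connected subsets of $Y$, called \emph{seeds}, each of volume between $\mu$ and $\mu+z$. This can be done greedily as long as the unused bags have a component of volume at least $\mu$. The used bags have volume at most $2q^4\mu\le2\vol(Y)/q$. If all components of the unused bags had volume less than $\mu$, then some union of them would have volume between $\vol(Y)/4$ and $\vol(Y)/2$. Its edges to the rest of $Y$ would have weight at most $4\vol(Y)/q<\varphi\vol(Y)/4$, which is impossible.

Let $\ell=\log^9n$; note that $q\ge4\ell/\varphi$. Fix two seeds, and delete from $Y$ any other bags of total volume at most $\varphi\mu/4$. Suppose a ball around one of the two seeds in the remaining graph has volume $x\le\vol(Y)/2$. Edges of weight at least $\varphi x-\varphi\mu/2\ge\varphi x/2$ leave it in this graph, so the next ball has volume at least $(1+\varphi/4)x$. Hence the two seeds are joined by a path with at most $\ell$ inner bags. Since $q^3\ell z\le\varphi\mu/4$, we can repeat this argument to get, for every pair of seeds, $q^3$ such paths with pairwise disjoint interiors. The interiors avoid the two seeds, and they may be empty.

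Choose $q$ seeds uniformly at random. Given that a particular pair is chosen, each of its paths meets a third chosen seed with probability at most $2\ell/q^3$. By Markov's inequality, more than half of its paths do so with probability at most $4\ell/q^3$. So the expected number of chosen pairs for which this happens is at most $2\ell/q\le1/2$. We repeat the choice until there are none.

Each chosen pair now has $q^3/2$ paths that avoid the other chosen seeds. We pick one path per pair greedily, with pairwise disjoint interiors. This is possible since fewer than $q^2\ell/2<q^3/2$ inner bags are used in total. Add each interior to one of its two seeds. The resulting sets are connected and pairwise adjacent, and each has volume at most $\mu+z+q\ell z\le2\mu$.
\end{proof}

\subsection{Step 4: Blocks}

Let $\beta=300/\alpha$. We maintain a family of disjoint routers, initially empty, and call the bags in them \emph{covered}. We test whether every uncovered bag $a$ can simultaneously send $\vol(a)$ flow units to the covered bags, with each edge of $H$ carrying at most $\beta$ times its weight.

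Suppose it cannot. A minimum cut then gives a set $X$ of uncovered bags with $e_H(X,\overline X)<\vol(X)/\beta$. Apply Lemma~\ref{lem:decomp} with $\epsilon=1/\beta$ to the graph $H[X]$, after replacing the stubs at each bag $a$ by one stub of weight $\vol(a)$. The resulting sets $Y$ are expanding, and $\sum_Ye_H(Y,\overline Y)\le3\vol(X)/\beta$. So one of them satisfies
\[e_H(Y,\overline Y)\le\alpha\vol(Y)/100.\]
If $\vol(Y)<Z$, then $\st(Y)<Z\le\st(\overline Y)$, and $Y$ is loose by Lemma~\ref{lem:H}(a). Hence $\vol(Y)\ge Z$, and Lemma~\ref{lem:router} gives a new router inside $Y$. We add it to the family and test again.

Eventually the flow exists. Contract each branch set of each router into a sink, whose supply is its volume. At most $6\beta\mu$ units start at or enter any vertex. By Theorem~\ref{thm:confluent}, we can partition $V(H)$ into connected sets, each containing exactly one branch set, and each of volume at most
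\[\mu^*=\mu\log^6n.\]
These sets, viewed as subsets of $C$, are the \emph{blocks}. They are connected in $G$, and each contains at most $\mu^*\le L$ terminals. The $q$ blocks of one router are pairwise adjacent.

Let $\Gamma$ be the weighted graph obtained from $H$ by contracting the $q$ blocks of each router into one vertex. Compute a minimum cut of $\Gamma$, and let $X$ be the set of bags on the side with fewer stubs. If the cut has weight less than
\[\lambda=\alpha q\mu/100,\]
then $\out_H(X)\le q\mu/20$ by Lemma~\ref{lem:H}(a). As $\vol(X)\ge q\mu$ and $Z\ge q\mu$, the set $X$ would be loose. Therefore every cut of $\Gamma$ has weight at least $\lambda$. (If $\Gamma$ has a single vertex, there is nothing to check.)

\subsection{Step 5: The Cut-Matching Game}

We are now given $k\ge L$ disjoint pairs of terminals, each with its members in different blocks. Following Rao and Zhou~\cite{RZ}, we give each round of the game its own random set of edges. In our setting the edges must also use distinct blocks.

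An \emph{element} is either one of the $k$ pairs, or an edge of $H$ between blocks of different routers. Every element touches exactly two blocks. Let
\[D=\log^2n,\qquad \rho=\frac1{128D^3\gamma\mu^*},\qquad \pi=\frac{\alpha\rho}{100}.\]
Our choice of $q$ ensures that $\rho\lambda\ge\log^2n$. We make the following independent random choices.
\begin{enumerate}
\item \emph{Sample} each edge with probability equal to its weight divided by $\mu^*$, and each pair with probability $\pi$.
\item \emph{Mark} each sampled element with probability $1/(4D)$. \emph{Keep} a marked element if no other marked element touches either of its blocks.
\item Give each kept edge a uniformly random color in $\{1,\dots,\gamma\}$.
\end{enumerate}
Let $\Gamma_j$ be the unweighted multigraph on $V(\Gamma)$ formed by the kept edges of color $j$. Let $T^*$ be the set of terminals of the kept pairs. We think of each terminal as located at the vertex of $\Gamma$ that contains it.

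\begin{lemma}\label{lem:sample}
With high probability, at least $k/L$ pairs are kept, and the following holds for every cut of $\Gamma$. If the cut has weight $x$, then it contains at least $\rho x$ edges of every $\Gamma_j$, and one of its sides contains at most $\rho x$ terminals of $T^*$.
\end{lemma}
\begin{proof}
The expected number of sampled elements touching a given block is at most $3$. So with high probability every block is touched by at most $D$ of them. Fix such a sample. Each sampled element is then kept with probability at least $1/(8D)$. Whether it is kept depends on at most $2D$ marks, and each mark affects at most $2D$ elements. Hence every set of sampled elements has a subset, containing at least a $1/(4D^2)$ fraction of it, whose members are kept independently.

Consider a cut of weight $x$. By the Chernoff bound, it contains at least $x/(2\mu^*)$ sampled edges, except with probability $e^{-\Omega(\rho x)}$. In the corresponding independent subset, the expected number of kept edges of color $j$ is then at least
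\[\frac{x}{2\mu^*}\cdot\frac1{4D^2}\cdot\frac1{8D\gamma}=2\rho x.\]
So there are at least $\rho x$ of them, except with probability $e^{-\Omega(\rho x)}$.

By Lemma~\ref{lem:H}(a), one side of the cut contains at most $4x/\alpha$ terminals. The expected number of sampled pairs with a terminal on that side is at most $\rho x/25$. So there are at most $\rho x/2$ such pairs, except with probability $e^{-\Omega(\rho x)}$.

There are at most $n^{O(i)}$ cuts of weight between $i\lambda$ and $(i+1)\lambda$, and $\rho\lambda\ge\log^2n$. We can therefore take a union bound over all cuts and colors.

In the same way, with high probability at least $\pi k/2$ pairs are sampled and at least $\pi k/(128D^3)$ are kept. Here we use that $1/\pi\le\sigma\poly(\Delta\log n)$, and we choose $c_0$ so that $L\ge128D^4/\pi$.
\end{proof}

We play the cut-matching game on $T^*$. In round $j$, the cut player splits $T^*$ into two equal halves. Let each terminal of one half supply a unit of flow, and let each terminal of the other half demand one. The net demand across a cut of $\Gamma$ is at most the number of terminals on either side. By Lemma~\ref{lem:sample}, this is at most the number of edges of $\Gamma_j$ in the cut. So $\Gamma_j$ has edge-disjoint simple paths that match the two halves perfectly, and we return this matching. By Theorem~\ref{thm:krv}, after at most $\gamma$ rounds we have an expander on $T^*$ with maximum degree at most $\gamma$.

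It remains to find its model. Start with the block of each terminal of $T^*$ as its branch set. Let $uv$ be an edge of the expander, and let $P$ be its path in $\Gamma_j$, which may have no edges. List the block of $u$, then the two blocks of each edge of $P$ in order, and then the block of $v$. Consecutive blocks in the list are adjacent in $G$: they are joined by an edge of $P$, or they belong to the same router. Add the inner blocks of the list to the branch set of $u$.

Every block is touched by at most one kept element, and every kept edge lies on at most one path. So no block is used twice, and we obtain the required model. This completes the proof of Theorem~\ref{thm:structural}.

\section{Graphs Without Junctions}\label{sec:nojunction}

In this section we prove Corollary~\ref{cor:seven} and Theorem~\ref{thm:edp}. The idea that edge-connectivity $4$ lets paths cross inside a wall is due to earlier work (see~\cite{KK}). We need it in the language of junctions.

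Let $U$ be a junction of order $2h+1$ in a graph $G$, where $h\ge6$. Fix its vertical and horizontal paths, ordered as in~\eqref{eq:order}, and let $o$ be a common vertex of the two middle paths. Distances in this section are measured in $G[U]$. By~\eqref{eq:order}, every path of $G[U]$ from $o$ to a side meets $h$ further vertical paths or $h$ further horizontal paths. In particular, $o$ is at distance at least $h$ from the sides.

Let $J$ be obtained from $G[U]$ by adding four new vertices, called \emph{poles}, each adjacent to all vertices of one side. By (J3), $J$ has no two disjoint paths joining the two pairs of opposite poles. The two paths theorem~\cite{Sey} then gives disjoint, pairwise non-adjacent sets $D_1,D_2,\ldots\subseteq U$ with $|N_J(D_i)|\le3$ and the following property. If we delete every $D_i$ and turn $N_J(D_i)$ into a clique, then the resulting graph $J_0$ can be drawn in a disc with the poles on the boundary.

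We call a non-empty connected set $D\subseteq U$ with $|N_J(D)|\le3$ a \emph{pocket}. Every component of every $D_i$ is a pocket.

\begin{observation}\label{obs:pocket}
A pocket at distance at most $h-5$ from $o$ is at distance at least $2$ from the sides.
\end{observation}
\begin{proof}
Suppose a pocket $D$ meets four of the vertical paths. One of them avoids $N_J(D)$, and so lies in $D$. Then all horizontal paths meet $D$, so one of them also lies in $D$. Thus all four poles are in $N_J(D)$, which is impossible. So $D$ meets at most three of the vertical paths, and similarly at most three of the horizontal ones. If $D$ is at distance $a$ from $o$ and at distance $b$ from a side, then a walk from $o$ through $D$ to that side shows that $h\le a+b+3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:seven}]
By Theorem~\ref{thm:junction}, it is enough to show that $h=O(\log n)$. Let $B_i$ be the ball of radius $i$ around $o$. A pocket that meets $B_{h-5}$ has the same neighbors in $G$ as in $J$, and they separate it from the sides. This contradicts $4$-connectivity. So $G[B_{h-5}]$ is a subgraph of $J_0$, and it is planar. For $i<h-5$, all neighbors in $G$ of the vertices of $B_i$ lie in $B_{i+1}$. Hence
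\[7|B_i|\le2|E(G[B_{i+1}])|\le6|B_{i+1}|,\]
and so $(7/6)^{h-5}\le n$.
\end{proof}

The \emph{line graph} of a multigraph $M$ has the edges of $M$ as its vertices, two of them being adjacent if they share an end.

\begin{lemma}\label{lem:line}
If a multigraph $M$ has no edge cut of size $1$ or $3$, then its line graph has no junction of order $13$.
\end{lemma}
\begin{proof}
Take a counterexample $M$ with fewest vertices, and let $U$ be the junction, so $h=6$. Call a vertex of $M$ \emph{inner} if all its edges belong to $U$ and none of them lies in a side.

We claim that at least four edges leave every non-empty connected set $X$ of inner vertices. Otherwise zero or two edges leave $X$. Delete $X$. If two edges left $X$ and their outer ends are distinct, join these ends by a new edge, and add it to $U$. Every cut of the new multigraph has the same size as some cut of $M$, and (J1) is preserved. A vertical or horizontal path starts and ends at edges that do not touch $X$. So its visits to $X$ can be shortcut, or replaced by the new edge if they use both edges leaving $X$. Conversely, the new edge can be replaced by a path through $X$. Both operations keep disjoint paths disjoint, so (J2) and (J3) are preserved. We get a smaller counterexample, which proves the claim.

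An end of the edge $o$ is inner, so it has degree at least $4$. Four of its edges form a $K_4$ in $J$, within distance $1$ from $o$. We show that one of them lies in a pocket $D$. This is clear if one of them lies in some $D_i$. Otherwise the $K_4$ is drawn in $J_0$, where three of its vertices form a triangle that separates the fourth from the poles. The same three vertices separate the fourth from the poles in $J$, and we let $D$ be the component containing the fourth after they are deleted.

By Observation~\ref{obs:pocket}, the ends of the edges in $D$ are all inner. They form a connected set $X$, and every edge leaving $X$ belongs to $N_J(D)$. So at most three edges leave $X$, contradicting the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edp}]
Let $M$ be the input multigraph, with isolated vertices removed. We may assume that $\LP\ge\log^2m$. By randomized rounding, we get paths for $k\ge\LP/2$ distinct demand pairs, such that each edge lies on at most $\kappa=O(\log m)$ of them.

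We reduce the degrees as follows. Replace each vertex of degree $d$ by a $(d\times d)$-grid in which every edge has multiplicity $4$, and attach its $i$th edge to the $i$th diagonal vertex. Call the result $M'$. A cut of $M'$ that splits one of the grids has at least four edges, and every other cut is a cut of $M$. So $M'$ has no cut of size $1$ or $3$. Its line graph $G$ has $O(m^2)$ vertices and constant maximum degree, and by Lemma~\ref{lem:line} it has no junction of order $13$.

Define an instance of NDP in $G$, whose demand pairs are the first and last edges of the $k$ paths. A path that enters a vertex of $M$ by its $i$th edge and leaves by its $j$th edge can follow row $i$ and column $j$ of the grid. In this way every edge of $M'$ is used at most $\kappa$ times, so the new instance has a fractional solution of value $k/\kappa$.

Theorem~\ref{thm:junction} now gives $k/\poly\log m$ node-disjoint paths in $G$. They are disjoint connected sets of edges of $M'$. After the grids are contracted, each of them contains a path of $M$ that joins the corresponding demand pair, and these paths are edge-disjoint.
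\end{proof}

\appendix
\section{Proofs Omitted from Section~\ref{sec:prelim}}

\subsection{Proof of Lemma~\ref{lem:decomp}}
Let $\eta=\epsilon/(c\log n)$, for a large constant $c$. We start with the single set $X$, and always split disconnected sets into their components. For each current set $Y$, we run an $O(\log n)$-approximation algorithm for sparsest cut~\cite{LLR}. If it finds a partition with $e(Y_1,Y_2)<\eta\,b_Y(Y_1)$ and $b_Y(Y_1)\le b_Y(Y_2)$, we split $Y$ accordingly. Otherwise $Y$ is $\Omega(\eta/\log n)$-well-linked.

In a split, $\out(Y_2)\le\out(Y)$ and $\out(Y_1)\le\frac34\out(Y)$. Charge the cut to the boundary edges of $Y$ at $Y_1$, at most $\eta$ per unit of weight. Each end of an edge is charged $O(\log n)$ times. So the total weight $x$ of the cut edges satisfies $x\le O(\eta\log n)(\out(X)+2x)$, which gives $x\le\epsilon\cdot\out(X)$. \qed

\subsection{Proof of Lemma~\ref{lem:rooted}}
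We prove a more general statement by induction on $|V(J)|$. Let $B_1,\dots,B_p$ be disjoint non-empty sets that may meet $T$, with $p\ge2x$. Call $B_i$ \emph{free} if it avoids $T$. We assume:
\begin{enumerate}
\item[(i)] each free set is connected, is adjacent to all other sets $B_j$, and cannot be separated from $T$ by deleting fewer than $x$ vertices outside it;
\item[(ii)] each component of a non-free set meets $T$.
\end{enumerate}
Call an edge \emph{useful} unless it has both ends in $T$ or it joins two different sets $B_i$.

Suppose no edge is useful. Then the free sets are single vertices, the other sets lie in $T$, and every edge leaving $T$ ends at a free vertex. There are at least $x$ free vertices, and they form a clique. If $T$ could not be matched into them, then by K\H{o}nig's theorem fewer than $x$ vertices would cover all edges leaving $T$. Some free vertex would lie outside this cover, contradicting (i). So the matching exists, and its edges are the required branch sets.

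Otherwise contract a useful edge $uv$. The new vertex belongs to $T$, or to $B_i$, if $u$ or $v$ did. If (i) still holds, we apply induction. If not, then $J$ has a set $X\supseteq\{u,v\}$ of exactly $x$ vertices that avoids some free set $B_i$ and separates it from $T$. Note that $X\ne T$, since $uv$ is useful. Let $Y$ be the component of $J-X$ containing $B_i$. By (i) and Menger's theorem, there are $x$ disjoint paths from $T$ to $X$ that avoid $Y$.

Consider the smaller graph $J[X\cup Y]$, with $X$ in place of $T$, and the sets $B_j\cap(X\cup Y)$. These sets are non-empty, because every other $B_j$ is adjacent to $B_i$. If a component of one of them avoids $X$, then it is a component of $B_j$ that avoids $T$. In that case $B_j$ was free, and it is contained in $Y$. It follows that (i) and (ii) hold for the new instance. We apply induction and extend the branch sets along the $x$ paths.

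Each step consists of maximum flow computations and makes one recursive call, so the algorithm runs in polynomial time. \qed

\end{document}
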